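\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\e{\varepsilon}
\def\cF{\mathcal{F}}
\def\cA{\mathcal{A}}
\def\cT{\mathcal{T}}
\def\cP{\mathcal{P}}

\begin{document}
\title{\bf Realization and Deformation of $3$-Dimensional Anosov Flows without Transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Teichm\"uller space of an arbitrary Anosov flow on a closed $3$-manifold, removing the transitivity hypothesis from a theorem of Gu and Shi. The construction needs no initial smoothness, and shows that every topological Anosov flow in dimension $3$ is orbit-equivalent to a smooth one. We answer Potrie's path-connectedness question for all Anosov flows in dimension $3$, and prove that a component of the space of Anosov flows is contractible unless its flows are skew with transversely orientable foliations, in which case it is homotopy equivalent to a circle. Finally, we give a necessary and sufficient condition for prescribed Jacobians to be realized in a given time-preserving conjugacy class.
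\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed connected smooth $3$-manifold with a Riemannian distance $d$. An \emph{orbit-equivalence} between two flows is a homeomorphism taking oriented orbits to oriented orbits. It is a \emph{conjugacy} if it also preserves time. A $C^1$ flow $\Phi$ is \emph{Anosov} if there is an invariant splitting
\[TM=E^{ss}\oplus T\mathcal O_\Phi\oplus E^{uu},\]
with $E^{ss}$ uniformly contracted and $E^{uu}$ uniformly expanded. We write $\cF^s,\cF^u$ for the weak foliations, and $C^{1+}$ for $C^1$ with H\"older derivative.

Gu and Shi \cite{GS} proved that, for a \emph{transitive} $C^{1+}$ Anosov flow on $M$, any two H\"older functions of zero pressure are realized as the stable and unstable Jacobians of an orbit-equivalent flow. They deduced the transitive case of a question of Potrie \cite[Question 1]{Po}. Our first purpose is to remove transitivity from these results. Our second is to decide when the realization can preserve time.

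\subsection{Realization in the orbit-equivalence class}

Let $\Phi$ be a $C^{1+}$ Anosov flow, and put
\[J^u_\Phi(p,t)=\log\|D\Phi^t|_{E^{uu}(p)}\|,\quad J^s_\Phi(p,t)=\log\|D\Phi^t|_{E^{ss}(p)}\|,\quad S_f(p,t)=\int_0^tf(\Phi^\tau p)\,d\tau .\]
For periodic $p$, the values over one period are written $J^u(p,\Phi)$, $J^s(p,\Phi)$ and $\int_pf$. Suppose that the basic sets of $\Phi$ include $k$ attractors and $l$ repellers. A H\"older function is \emph{$u$-admissible} if its pressure is zero on each attractor and negative on every other basic set. It is \emph{$s$-admissible} if the same holds with repellers in place of attractors. Let $\cP^u$ and $\cP^s$ be the sets of H\"older cohomology classes, over all of $M$, of such functions.

A \emph{marked flow} $(\Psi,H)$ is a $C^{1+}$ Anosov flow on $M$ with a bi-H\"older orbit-equivalence $H$ from $\Phi$ to $\Psi$. Two marked flows are equivalent if $H'H^{-1}$ becomes a $C^{1+}$ diffeomorphism, and remains an orbit-equivalence, after its values are slid continuously along orbits. The quotient is the \emph{Teichm\"uller space} $\cT(\Phi)$. The pull-backs $H^*J^u_\Psi$ and $H^*J^s_\Psi$ are H\"older cocycles over $\Phi$, so they are cohomologous to $-S_{f_u}$ and $S_{f_s}$ for some H\"older functions. We call $([f_u],[f_s])$ the \emph{Jacobian classes} of $(\Psi,H)$.

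\begin{theoalph}\label{A}
For every $C^{1+}$ Anosov flow $\Phi$ on $M$, the Jacobian classes define a surjection
\[\cT(\Phi)\longrightarrow\cP^u\times\cP^s\]
whose fibers are parametrized by $\RR^{k-1}\times\RR^{l-1}$. In particular, given H\"older functions $f_u,f_s$, there is a marked flow with
\[J^u(Hp,\Psi)=-\int_pf_u\quad\text{and}\quad J^s(Hp,\Psi)=\int_pf_s\quad\text{for all periodic }p\]
if and only if $f_u$ is $u$-admissible and $f_s$ is $s$-admissible.
\end{theoalph}

For transitive flows $k=l=1$, and this is \cite[Theorem A]{GS}. In general there are $k+l-2$ further moduli, which the Jacobians do not detect. They rescale transverse length independently in the different basins.

The construction also applies to topological Anosov flows (Definition \ref{top}). Shannon \cite{Sh} proved that the transitive ones have smooth models. The non-transitive case is recorded as open in \cite{BI}.

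\begin{theoalph}\label{B}
Every topological Anosov flow on $M$ is orbit-equivalent to a $C^\infty$ Anosov flow, by a homeomorphism arbitrarily $C^0$-close to the identity.
\end{theoalph}

\subsection{The space of Anosov flows}

For $r\in\{1,2,\dots,\infty\}$, let $\cA^r(M)$ be the space of $C^r$ Anosov vector fields and $\cA^r(\Phi)$ the path component of $\Phi$. A flow is \emph{$\RR$-covered} if the leaf space of the lift of $\cF^s$ to $\widetilde M$ is a line. It is \emph{skew} if, in addition, it is not orbit-equivalent to a suspension \cite{Ba,Fe}.

\begin{theoalph}\label{C}
Let $\Phi\in\cA^r(M)$, transitive or not.
\begin{enumerate}
\item $\cA^r(\Phi)$ consists exactly of the elements of $\cA^r(M)$ that are orbit-equivalent to $\Phi$ by a homeomorphism homotopic to the identity.
\item If $\Phi$ is skew with transversely orientable weak foliations, then $\cA^r(\Phi)\simeq\mathbb S^1$. Otherwise $\cA^r(\Phi)$ is contractible.
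\end{enumerate}
\end{theoalph}

The first item answers Potrie's question in dimension $3$. Besides the transitive case \cite[Theorem B]{GS}, the closest result is that of Bowden and Massoni \cite{BoM}, who obtain paths of \emph{projectively} Anosov flows in the oriented setting.

\begin{remark}
The second item corrects \cite[Theorem C]{GS}, which asserts that $\cA^r(\Phi)\simeq{\rm Diff}^r_0(M)$ for transitive $\Phi$. The two statements disagree for skew flows with transversely orientable foliations on non-Seifert manifolds. Such flows exist on hyperbolic manifolds \cite{Fe}, where ${\rm Diff}_0^r(M)$ is contractible. The argument of \cite{GS} treats the orbit-equivalence given by structural stability as single-valued along loops of flows. We shall see that the one-step-up map of a skew flow is the monodromy of a loop. On a hyperbolic manifold, continuation along this loop takes a periodic orbit to a different one, so the loop is essential.
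\end{remark}

\subsection{Realization in the conjugacy class}

Let $R$ be a small rectangle in a local cross-section of $\Phi$, with sides in weak stable and weak unstable leaves. Lift $\partial R$ to a path in the strong foliations. Its endpoints differ by a flow time $\Delta(R)$, the \emph{temporal distance}. Given a marked flow $(\Psi,H)$, let $\ell(R)$ be the diameter of $H(R)$, projected to a local cross-section of $\Psi$. For a cocycle $a$, put $\|a\|=\max_{M\times[0,1]}|a|$.

\begin{theoalph}\label{D}
Let $\Phi$ be a $C^{1+}$ Anosov flow on $M$. A point of $\cT(\Phi)$ has a representative whose marking is a conjugacy if and only if, for some $C,\alpha>0$ and all small rectangles,
\begin{equation}\label{temporal}
|\Delta(R)|\le C\,\ell(R)^{1+\alpha}.
\end{equation}
This representative is unique up to $C^{1+}$ conjugacy. Condition \eqref{temporal} holds whenever $\|S_{f_u}+J^u_\Phi\|$ and $\|S_{f_s}-J^s_\Phi\|$ are smaller than a positive constant depending only on $\Phi$.
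\end{theoalph}

In \cite[Theorem F]{GS} a conjugacy is obtained when the strong unstable foliation is $C^1$ and only the unstable Jacobian changes. That paper leaves open whether both Jacobians of a contact flow can be prescribed. The first item below gives the exact answer.

\begin{coralph}\label{E}
\begin{enumerate}
\item Let $\Phi$ be a smooth contact Anosov flow, and let $f_u,f_s$ be H\"older with zero pressure. They are the Jacobian classes of a marked flow whose marking is a conjugacy if and only if $\theta_u+\theta_s>1$, where
\[\theta_u=\inf_{p\ {\rm periodic}}\frac{J^u(p,\Phi)}{-\int_pf_u},\qquad \theta_s=\inf_{p\ {\rm periodic}}\frac{J^s(p,\Phi)}{\int_pf_s}.\]
Both alternatives occur for every such $\Phi$.
\item For every $1<r<2$, the geodesic flow of a closed hyperbolic surface is conjugate, but not $C^1$ conjugate, to a $C^r$ Anosov flow preserving a volume with $C^{r-1}$ density.
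\end{enumerate}
\end{coralph}

Gogolev and Rodriguez Hertz \cite{GRH} proved that conjugate volume-preserving $C^r$ Anosov flows on $3$-manifolds, $r>2$, are smoothly conjugate unless they are constant-roof suspensions. See \cite{GLRH} for dissipative flows. The second item shows that the threshold $2$ cannot be lowered. We do not settle the case $r=2$.

\begin{remark}
Building smooth structures from transverse measures is the method of Cawley \cite{Ca} and Asaoka \cite{As}, and it underlies \cite{GS}. For the measures on a transitive set, see also Haydn \cite{Hay}. We construct them by Patterson's averaging \cite{Pa}. The use of Frink's lemma for expansive systems follows Fathi \cite{Fa}, and deforming families by interpolating potentials follows Farrell and Gogolev \cite{FG}. The main additions here are the extension of the measures across the non-attracting dynamics, their construction without smoothness, and the treatment of the flow direction by \emph{clocks} (Section \ref{s4}).
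\end{remark}

\noindent{\bf Organization of this paper:}
Section \ref{s2} prepares cocycles and pressure for topological Anosov flows. Section \ref{s3} classifies transverse conformal measures. Section \ref{s4} proves Theorems \ref{A} and \ref{B}, Section \ref{s5} proves Theorem \ref{C}, and Section \ref{s6} proves Theorem \ref{D} and Corollary \ref{E}.

\section{Preliminaries}\label{s2}

We use the standard theory of smooth Anosov flows as in \cite{FH}. This includes structural stability, the spectral decomposition, the Liv\v sic theorem, the H\"older continuity of the splitting, and the $C^{1+}$ regularity of the weak foliations of a $C^{1+}$ flow in dimension $3$. The symbol $\asymp$ means equality up to a uniformly bounded factor.

\subsection{Topological Anosov flows}

\begin{definition}\label{top}
A continuous flow $\Phi$ on $M$ is a \emph{topological Anosov flow} if the following hold.
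\begin{itemize}
\item[(T1)] $M$ is covered by \emph{product charts} $(x,y,z)$ in which $\Phi^t$ adds $t$ to $z$. The transition maps are locally of the form $(h_1(x),h_2(y),z+\tau(x,y))$. The level sets of $x$ and of $y$ are the \emph{stable} and \emph{unstable plaques}, and they define $\cF^s$ and $\cF^u$.
\item[(T2)] For each $\e>0$ there is $\delta>0$ with this property. If $p,q$ lie in a stable plaque and $d(p,q)<\delta$, there is a homeomorphism $h$ of $[0,\infty)$ such that $\Phi^tp$ and $\Phi^{h(t)}q$ stay in a common stable plaque, at distance less than $\e$. This distance tends to $0$, uniformly in $(p,q)$. The same holds for unstable plaques and the reversed flow.
\end{itemize}
\end{definition}

This is the usual class of expansive flows without singular orbits \cite{BM,Sh}. Property (T1) is the structure theorem of \cite{IM,Pat}, and (T2) is the uniform contraction of local stable and unstable sets of an expansive flow. We use finite atlases whose charts extend to neighborhoods of their closures.

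\subsection{Cocycles over flows}

A \emph{cocycle} is a continuous function with $a(p,t+t')=a(p,t)+a(\Phi^tp,t')$. Say that $q$ \emph{$\e$-follows $p$ up to time $t$} if there is a continuous increasing $h$ with $h(0)=0$ and $d(\Phi^\tau p,\Phi^{h(\tau)}q)<\e$ for $0\le\tau\le t$. Following \cite{Wal}, call $a$ a \emph{Walters cocycle} if for every $\eta>0$ there is $\e>0$ such that this situation implies
\[|a(p,t)-a(q,h(t))|<\eta .\]
A family is \emph{equi-Walters} if $\e$ can be chosen uniformly. H\"older cocycles over smooth Anosov flows are Walters, and the property is preserved by orbit-equivalences.

\begin{lemma}\label{beta}
Let $a$ be Walters. There is a unique continuous function $\beta_a(p,q)$, defined for nearby points of a stable plaque, such that
\[\beta_a(p,q)+\beta_a(q,q')=\beta_a(p,q'),\qquad \beta_a(p,\Phi^tp)=a(p,t).\]
With $h$ as in {\rm(T2)}, it is $\beta_a(p,q)=\lim_{t\to\infty}\big(a(p,t)-a(q,h(t))\big)$.
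\end{lemma}

\begin{proof}
The Walters property, applied to the tails of the two orbits, shows that the limit exists uniformly and tends to $0$ with $d(p,q)$. Two choices of $h$ differ by $o(1)$, so the limit is independent of $h$ and is additive. Fix a large $t$ and $t'=h(t)$. Then
\[\beta_a(p,q)=a(p,t)-a(q,t')+\beta_a(\Phi^tp,\Phi^{t'}q),\]
and this persists for nearby pairs with the last term uniformly small. Continuity follows. Any function as in the statement satisfies the same identity, which gives uniqueness.
\end{proof}

In a product chart we therefore have $\beta_a(p,q)=G(q)-G(p)$, where
\[G(x,y,z)=\beta_a\big((x,0,0),(x,y,z)\big).\]
The function $G$ is jointly continuous in a continuous equi-Walters family. It is H\"older when $\Phi$ is $C^{1+}$ and $a$ is H\"older, because the limit then converges exponentially.

A topological Anosov flow comes with no H\"older structure. The next lemma provides a substitute.

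\begin{lemma}\label{bump}
For every $p_0\in M$ there is a continuous $v\ge0$, with $v(p_0)>0$ and arbitrarily small support, such that $S_v$ is Walters.
\end{lemma}

\begin{proof}
Work in a product chart around $p_0$. For $o$ near $p_0$, let $I_\e(o,t)$ be the set of $x$-coordinates of points that $\e$-follow $o$ up to time $t$. Fix a small $\e_1>0$. We claim that for every $\e>0$ there is $T_0>0$ with
\begin{equation}\label{improve}
I_{\e_1}(o,t)\subset I_\e(o,t-T_0)\qquad(t\ge T_0).
\end{equation}
Let $q$ $\e_1$-follow $o$ up to time $t$. Take a nearby point $w$ in the unstable plaque of $\Phi^to$ and the stable plaque of $\Phi^{h(t)}q$. By (T2), the past of $w$ follows that of $\Phi^to$, and does so within $\e$ after a uniform time $T_0$. The matched points on the orbits of $w$ and $q$ remain in a common chart. They have the same $x$-coordinate at the end, hence throughout, by (T1). The point of the orbit of $w$ matched with $o$ proves \eqref{improve}.

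Let $\delta$ correspond to $\e_1/2$ in (T2). Fix $\e<\min(\delta/3,\e_1/6)$, the corresponding $T_0$, and a compact box $U=I\times I'\times I''$ around $p_0$ of diameter less than $\delta/3$. For $u,u'\in I$ put
\[n(u,u')=\sup\{t\ge0:\ u,u'\in I_\e(o,t)\text{ for some }o\in U\},\qquad \sup\emptyset=0.\]
This is finite for $u\ne u'$, by \eqref{improve} with arbitrarily small $\e$. It tends to infinity as $|u-u'|\to0$. Moreover,
\begin{equation}\label{ultra}
n(u,u'')\ge\min\{n(u,u'),n(u',u'')\}-T_0 .
\end{equation}
To see this, let $p_1,q_1$ $\e$-follow $o_1$ and let $p_2,q_2$ $\e$-follow $o_2$, up to time $t$, where $x(p_1)=u$, $x(q_1)=x(p_2)=u'$ and $x(q_2)=u''$. By (T2), $p_2$ $(\e_1/2)$-follows $q_1$ forever. Thus the length-$t$ segments of $o_1$ and $o_2$ are both matched with initial segments of the orbit of $q_1$. By symmetry, assume that the first of these initial segments is the shorter. Composing the matchings, $q_2$ $\e_1$-follows $o_1$ up to time $t$. Now \eqref{improve} gives $u,u''\in I_\e(o_1,t-T_0)$.

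By \eqref{ultra}, the function $\rho=2^{-n/T_0}$ satisfies $\rho(u,u'')\le2\max\{\rho(u,u'),\rho(u',u'')\}$. Frink's lemma \cite{Fr} gives a metric $\bar\rho$ with $\rho/4\le\bar\rho\le\rho$. For small $c$, the function $\chi=\max\{0,c-\bar\rho(\cdot,x(p_0))\}$ is continuous, is supported inside $I$, and satisfies
\[|\chi(u)-\chi(u')|\le2^{-n(u,u')/T_0}.\]
Construct $\chi'(y)$ in the same way from the reversed flow, shrinking $U$ if needed. Let $v=\chi(x)\chi'(y)\psi(z)$, where $\psi$ is a bump function supported inside $I''$.

Suppose that $q$ $\e'$-follows $p$ up to time $t$, with $\e'$ very small. Consider a complete passage of the orbit of $p$ through $U$ at time $\tau$. Its contribution to $S_v$ differs from that of the matched passage of $q$ by at most
\[C\min\{\omega(\e'),\ 2^{-(t-\tau)/T_0}+2^{-\tau/T_0}\},\]
where $\omega(\e')\to0$ as $\e'\to0$. Passage times are uniformly separated, so the sum of these errors tends to $0$ with $\e'$, uniformly in $t$. The incomplete passages at the two ends contribute $O(\omega(\e'))$.
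\end{proof}

Call $\Phi$ \emph{synchronized} if the cocycle $(p,t)\mapsto t$ is Walters. Smooth Anosov flows are synchronized. A finite sum of the functions in Lemma \ref{bump} is positive everywhere, and its integral can be used as a new time. So every topological Anosov flow has a synchronized time change. \emph{From now on $\Phi$ is synchronized.}

Apply Lemma \ref{beta} to the time cocycle, for $\Phi$ and for its reverse. The level sets of the resulting functions $G$ in the plaques form invariant continuous one-dimensional foliations $\cF^{ss}$ and $\cF^{uu}$. Along them, (T2) holds with $h(t)=t$. A compact arc in a leaf of $\cF^{uu}$ is called a \emph{$u$-arc}. We measure $u$-arcs by the length
\[\sigma=\sum_j\rho_j\,|dx_j|,\]
where $(\rho_j)$ is a partition of unity subordinate to the product charts, and we write $|\gamma|=\sigma(\gamma)$. The leaves are complete lines, and the $u$-arcs of length at most $R$ form a compact family. By subdividing such arcs and using (T2), we get:
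\begin{itemize}
\item[(U1)] $\sup_{|\gamma|\le R}|\Phi^{-t}\gamma|$ is bounded for $t\ge0$ and tends to $0$ as $t\to\infty$.
\item[(U2)] If $a$ is Walters, $t\ge0$, $|\Phi^t\gamma|\le R$ and $p,q\in\gamma$, then $|a(p,t)-a(q,t)|\le C(R)$.
\end{itemize}

\subsection{Attractors and pressure}

An \emph{attractor} is a minimal set of $\cF^u$. For smooth flows this agrees with the usual notion. The \emph{basin} of an attractor is the union of the stable leaves that meet it.

\begin{lemma}\label{basins}
There are finitely many attractors $A_1,\dots,A_k$. Their basins $B_i$ are open and disjoint, and compact subsets of $B_i$ are uniformly attracted to $A_i$. Every nontrivial $u$-arc meets $B=\bigcup_iB_i$.
\end{lemma}

\begin{proof}
An attractor contains the unstable plaques of its points. So its basin is open and contains a neighborhood of it of uniform size. Attraction follows from (T2), and implies disjointness and finiteness. The set $K=M\setminus B$ is compact and invariant. If it contained a nontrivial $u$-arc, then by (U1) it would contain arbitrarily long ones. It would then contain a leaf of $\cF^{uu}$, hence a leaf of $\cF^u$, hence an attractor, which is absurd.
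\end{proof}

We keep the notation $K=M\setminus B$. For $\Lambda\in\{A_1,\dots,A_k,K\}$ and a Walters cocycle $a$, put
\[Z_\Lambda(a,t)=\sup\sum_{p\in E}e^{-a(p,t)},\qquad P_\Lambda(-a)=\limsup_{t\to\infty}\frac1t\log Z_\Lambda(a,t).\]
The supremum is over unit $u$-arcs $\gamma$ and sets $E\subset\gamma\cap\Lambda$ such that $\Phi^tE$ is $1$-separated along its leaf. By (U2), changing these two lengths changes $Z_\Lambda$ by a bounded factor. Lengths grow at most exponentially, so $P_\Lambda$ is finite, with the convention $P_\emptyset=-\infty$. It is convex and $1$-Lipschitz for $\|\cdot\|$.

This is the usual topological pressure on $\Lambda$. Indeed, each $A_i$ is saturated by $\cF^u$ and $K$ is saturated by $\cF^s$. Hence every forward orbit in $\Lambda$ is closely followed by the orbit of a point of $\Lambda$ on one of finitely many fixed $u$-arcs. For smooth flows, the variational principle shows that $P_K$ is the largest pressure of a non-attracting basic set.

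We call $a$ \emph{admissible} if $P_{A_i}(-a)=0$ for all $i$ and $P_K(-a)<0$. Thus, for a smooth flow, $f$ is $u$-admissible exactly when $-S_f$ is admissible.

\section{The Radon--Nikodym Realization without Transitivity}\label{s3}

Let $a$ be Walters, and let $Y$ be $M$, an attractor or a basin. An \emph{$a$-conformal family} on $Y$ is a locally finite measure $\nu$ on the part in $Y$ of each leaf of $\cF^{uu}$, such that
\begin{equation}\label{conf}
\nu(hE)=\int_Ee^{\beta_a(p,hp)}\,d\nu(p)
\end{equation}
for every local holonomy $h$ of $\cF^s$ between $u$-arcs in $Y$. In particular,
\begin{equation}\label{scale}
\nu(\Phi^tE)=\int_Ee^{a(p,t)}\,d\nu(p).
\end{equation}
The family is \emph{positive} if it charges every nontrivial $u$-arc in $Y$. Formula \eqref{conf} extends $\nu$ to all transversals of $\cF^s$. In a product chart we then have $\nu=e^G\,dm(x)$ for a measure $m$ on the $x$-axis. In this form the notion is invariant under orbit-equivalence.

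\begin{theorem}\label{RN}
A positive $a$-conformal family on $M$ exists if and only if $a$ is admissible. In that case, fix nontrivial $u$-arcs $\gamma_i\subset A_i$.
\begin{enumerate}
\item For each $i$ there is a unique $a$-conformal family $\nu_i$ on $M$ carried by $B_i$ with $\nu_i(\gamma_i)=1$.
\item The positive families are exactly the sums $\sum w_i\nu_i$ with all $w_i>0$.
\item The $\nu_i$ are weakly continuous in continuous equi-Walters families of admissible cocycles.
\end{enumerate}
\end{theorem}

We first derive estimates from the existence of a family.

\begin{lemma}\label{gibbs}
A nonzero conformal family on an attractor is positive. If $\nu$ is a positive $a$-conformal family on $Y$, where $Y$ is $M$ or an attractor, then
\begin{equation}\label{eqgibbs}
\nu(\gamma)\asymp e^{-a(p,t)}\qquad\text{for }p\in\gamma\subset Y,\ t\ge0,\ |\Phi^t\gamma|\asymp1 .
\end{equation}
Moreover $\nu$ has no atoms, and $a(p,t)\ge\lambda t-C$ on $Y\times[0,\infty)$ for some $\lambda>0$.
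\end{lemma}

\begin{proof}
Suppose that a nontrivial $u$-arc $\gamma$ in an attractor is null. The arcs $\Phi^t\gamma$ are null and accumulate on a complete strong unstable leaf. That leaf is null by \eqref{conf}, and so are its flow images. Their union is dense in the attractor, so \eqref{conf} gives $\nu=0$.

For a positive family, the local form $e^Gdm$ and compactness give $\nu(\gamma)\asymp1$ when $|\gamma|\asymp1$. Then \eqref{scale} and (U2) give \eqref{eqgibbs}.

Let $\gamma_t$ be the $u$-arc of length $2$ centered at $\Phi^tp$. By (U1), there is $T$ such that $\Phi^{-T}\gamma_{t+T}$ always lies in the middle half of $\gamma_t$. Its complement in $\gamma_t$ carries a definite proportion of the mass. By (U2), this remains true after applying $\Phi^{-t}$. Hence $\nu(\Phi^{-nT}\gamma_{nT})\le C(1-c)^n$ for a uniform $c>0$. Together with \eqref{eqgibbs}, this gives the last two assertions.
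\end{proof}

\begin{proof}[Proof of Theorem \ref{RN}]
Let $N_R$ be the set of points within distance $R$ of $K$ along their strong unstable leaf. Since $K$ is saturated by $\cF^s$, the set $N_R$ is a compact neighborhood of $K$. It is disjoint from the attractors.

\medskip\noindent\emph{Step 1: necessity.}
Let $\nu$ be a positive family on $M$. By \eqref{eqgibbs}, $Z_{A_i}(a,t)\asymp1$, so $P_{A_i}(-a)=0$.

By Lemma \ref{basins} and compactness, there is $r\in(0,1)$ such that every unit $u$-arc contains an arc of length $r$ disjoint from $N_r$. Choose $T$ with $\Phi^{-t}N_3\subset N_r$ for $t\ge T$, and put $E_n=\Phi^{-nT}N_3$. Let $\gamma$ be a unit $u$-arc. For large $n$, cut $\Phi^{nT}\gamma$ into pieces with lengths in $[1,2]$. A piece that meets $\Phi^{nT}E_{n+1}\subset N_r$ lies in $N_3$, and a definite proportion of its mass lies outside $N_r$. Pulling back with (U2), we get
\[\nu(\gamma\cap E_{n+1})\le(1-c)\,\nu(\gamma\cap E_n).\]
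By \eqref{eqgibbs}, $Z_K(a,t)\le C\sup_{|\gamma|=1}\nu(\gamma\cap\Phi^{-t}N_3)$. This decays exponentially, so $P_K(-a)<0$.

\medskip\noindent\emph{Step 2: existence on an attractor.}
From now on $a$ is admissible. Fix $A=A_i$ and put
\[\nu_t(E)=\int_{\Phi^tE}e^{-a(\Phi^{-t}q,t)}\,d\sigma(q),\qquad Z(t)=\sup_{\gamma\subset A,\ |\gamma|=1}\nu_t(\gamma).\]
For large $t$, cut $\Phi^t\gamma$ into pieces with lengths in $[1,2]$. By (U2), $\nu_t(\gamma)$ is comparable to the sum of $e^{-a(p,t)}$ over one point $p$ from the preimage of each piece. This has three consequences for large $t$:
\begin{itemize}
\item $Z(t)\asymp Z_A(a,t)$;
\item $Z(t+t')\le CZ(t)Z(t')$ for all $t'\ge0$;
\item on arcs of length bounded below, a local holonomy changes $\nu_t(\gamma)$ by a bounded factor.
\end{itemize}
Since $Z$ has growth rate zero, the second property forces $Z(t)\ge1/C$ for large $t$. So $L(s)=\int_0^\infty e^{-st}Z(t)\,dt$ is finite for $s>0$ and tends to infinity as $s\downarrow0$. The measures
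\[\mu_s=L(s)^{-1}\int_0^\infty e^{-st}\nu_t\,dt\]
give mass at most $1$ to unit arcs in $A$. We claim that for a local holonomy $h:\gamma\to\gamma'$ in $A$ and a continuous function $\varphi$,
\begin{equation}\label{asym}
\int_{\gamma'}\varphi\,d\mu_s-\int_\gamma\varphi(hp)\,e^{\beta_a(p,hp)}\,d\mu_s(p)\longrightarrow0\qquad(s\downarrow0).
\end{equation}
Write $hp\in\cF^{ss}(\Phi^{\eta(p)}p)$, with $\eta$ continuous. Expand both terms as sums over $j$ of integrals against $|dx_j|\,dt$, and match $(hp,t)$ with $(p,t+\eta(p))$. For large $t$, the points $\Phi^thp$ and $\Phi^{t+\eta(p)}p$ are $o(1)$-close in a stable plaque. So they have the same coordinate $x_j$, and the matching preserves $|dx_j|\,dt$ by Fubini's theorem. The two weights are
\[e^{-st-a(hp,t)}\rho_j(\Phi^thp)\qquad\text{and}\qquad e^{-s(t+\eta(p))+\beta_a(p,hp)-a(p,t+\eta(p))}\rho_j(\Phi^{t+\eta(p)}p).\]
By Lemma \ref{beta}, the ratio of the exponentials tends uniformly to $1$ as $t\to\infty$ and $s\to0$. The values of $\rho_j$ differ by $o(1)$. Let $U_j$ be the domain of the $j$th chart. Then $\sum_j1_{U_j}|dx_j|$ is bounded on unit arcs, so by (U2) the error at time $t$ is $o(1)e^{-st}Z(t)$. Bounded times contribute $O(1/L(s))$. This proves \eqref{asym}.

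Choose finitely many $u$-arcs in $A$ such that the stable plaques through their open middle thirds cover $A$. By the third property above, the total $\mu_s$-mass of the middle thirds is bounded below as $s\downarrow0$. Take a sequence $s\downarrow0$ along which $\mu_s$ converges weakly on these arcs. By \eqref{asym}, it converges locally on every leaf in $A$, and the limit is a nonzero conformal family.

\medskip\noindent\emph{Step 3: uniqueness on an attractor.}
By Lemma \ref{gibbs}, two nonzero families $\nu,\nu'$ on $A$ are comparable on all short arcs. So $\nu\ge c\nu'$ for some $c>0$. Take $c$ maximal. If the conformal family $\nu-c\nu'$ were nonzero, it would dominate a positive multiple of $\nu'$. Hence $\nu=c\nu'$.

\medskip\noindent\emph{Step 4: extension to $M$.}
A small $u$-arc in $B_i$ is carried into $A_i$ by a long flow followed by a local holonomy. Define $\nu_i$ on it by \eqref{conf} and \eqref{scale}. After flowing further, two choices differ by a local holonomy between arcs of $A_i$. So the definition is consistent, and gives the unique conformal extension to $B_i$. Extend it by zero to $M$. As $B_i$ is saturated by $\cF^s$, only local finiteness remains to be checked.

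The set
\[Q=\overline{M\setminus N_1}\cup\Phi^{-1}\big(\overline{M\setminus N_1}\big)\]
is a compact subset of $B$. Hence $\nu_i(\gamma\cap Q)$ is uniformly bounded over unit arcs. Every orbit in $B$ eventually leaves $N_1$. So each $p\in B$ either lies in $Q$ or satisfies $\Phi^np\in N_1\cap Q$ for some integer $n\ge0$. Let $\gamma$ be a unit arc. Cover $\Phi^n\gamma\cap N_1$ by arcs of length $4$ centered at a $1$-separated set of points of $K$. By (U1), the preimages of these points lie in a bounded enlargement of $\gamma$. Now (U2) gives
\begin{equation}\label{tail}
\nu_i\{p\in\gamma:\Phi^np\in N_1\cap Q\}\le CZ_K(a,n).
\end{equation}
The right side is summable because $P_K(-a)<0$. Thus $\nu_i$ is locally finite.

The same covering shows that any conformal family on $M$ satisfies $\nu(\gamma\cap K)\le CZ_K(a,n)\to0$. It is therefore a combination of the $\nu_i$. By Lemma \ref{basins}, it is positive exactly when all the coefficients are positive.

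\medskip\noindent\emph{Step 5: continuity.}
Let $a_n\to a$ in an equi-Walters family of admissible cocycles. Then $\beta_{a_n}\to\beta_a$ uniformly. Normalize the families on $A_i$ so that the supremum of the masses of unit arcs is $1$. Every weak limit is a nonzero $a$-conformal family. By Step 3 and the absence of atoms, the families normalized on $\gamma_i$ converge. By \eqref{conf}, they converge locally on $B_i$. Finally,
\[Z_K(a_n,t)\le e^{(t+1)\|a_n-a\|}Z_K(a,t),\]
so the tails in \eqref{tail} are uniformly summable for large $n$. This gives convergence on $M$.
\end{proof}

\begin{proposition}\label{cone}
Admissible cocycles exist. Moreover, let $(a_\kappa,\nu_\kappa)$, $\kappa\in\partial\mathbb D^n$, be a continuous equi-Walters family of cocycles with positive conformal families. Then it extends to such a family over $\mathbb D^n$.
\end{proposition}

\begin{proof}
By Lemma \ref{bump}, choose Walters cocycles $b_i=S_{v_i}$, with $v_i\ge0$ supported in $B_i$ and positive on $A_i$. For any Walters $a$, the function $c\mapsto P_{A_i}(-a-cb_i)$ decreases with slopes bounded away from $0$ and $-\infty$. So it has a unique zero $c_i(a)$, which depends continuously on $a$. Put
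\[\mathcal N(a)=a+\sum_ic_i(a)\,b_i .\]
Each $b_i$ vanishes on $K$ and on the other attractors. So $\mathcal N(a)$ is admissible whenever $P_K(-a)<0$, and $\mathcal N$ fixes admissible cocycles. Applying $\mathcal N$ to $a(p,t)=Lt$ with $L$ large gives an admissible cocycle $a_*$.

At the point $\lambda\kappa\in\mathbb D^n$, use $\mathcal N(\lambda a_\kappa+(1-\lambda)a_*)$. It is admissible because $P_K$ is convex. Give it the weights $w_i=\lambda\nu_\kappa(\gamma_i)+1-\lambda$, and apply Theorem \ref{RN}.
\end{proof}

\section{The Teichm\"uller Space of an Anosov Flow}\label{s4}

\subsection{Smooth structures from conformal families}

A \emph{conformal pair} $\nu=(\nu^u,\nu^s)$ consists of a positive conformal family for $\Phi$ and one for the reversed flow. In a product chart write $\nu^u=e^G\,dm(x)$, and let $\bar x$ be a primitive of $m$. By Lemma \ref{gibbs}, $\bar x$ is a continuous strictly increasing function of $x$. Define $\bar y$ from $\nu^s$ in the same way. On the overlap of two charts,
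\begin{equation}\label{trans}
d\bar x'/d\bar x=\pm e^{G-G'},
\end{equation}
and similarly for $\bar y$. So the coordinates $(\bar x,\bar y)$ define a transverse $C^1$ structure. It remains to supply the third coordinate.

\begin{definition}
A \emph{clock} for $\nu$ is a family of continuous functions $T_j$, defined on the sets of an open cover of $M$ and strictly increasing along orbits, such that each $T_j-T_{j'}$ is locally a $C^1$ function of $(\bar x,\bar y)$.
\end{definition}

A convex combination of two clocks, taken on a common refinement, is again a clock.

\begin{proposition}\label{clock}
Every conformal pair has a clock. For any clock, the charts $(\bar x,\bar y,T_j)$ define a $C^1$ manifold $M_\nu$ with underlying space $M$. The fields $\partial/\partial T_j$ generate a $C^1$ Anosov flow $\Psi$ on $M_\nu$ with the same oriented orbits as $\Phi$.
\end{proposition}

\begin{proof}
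Cover $M$ by finitely many open boxes $V_i=I_i\times I'_i\times(-e_i,e_i)$, each with closure inside a product chart $U_i$. Fix a smooth function $\chi\ge0$ that is positive exactly on $(0,1)$. Put
\[g_i=\chi(\hat x)\chi(\hat y),\]
where $\hat x,\hat y$ are the affine functions of $\bar x,\bar y$ that take $I_i,I_i'$ to $(0,1)$. Let $\Theta_i(z)$ be smooth, equal to $0$ for $z\le-e_i$ and to $1$ for $z\ge e_i$, with positive derivative in between.

Cover $M$ by open sets $W_j$ so small that $W_j\subset U_i$ whenever $W_j$ meets $\overline{V_i}$. On $W_j$ define
\begin{equation}\label{T}
T_j=\sum_{i:\ W_j\cap\overline{V_i}\ne\emptyset}g_i\,\Theta_i(z_i).
\end{equation}
Since the $V_i$ cover $M$, the function $T_j$ increases strictly along orbits. A term that occurs in only one of $T_j,T_{j'}$ comes from a box $\overline{V_i}$ disjoint from $W_j\cap W_{j'}$. On that intersection it is locally equal to $0$ or to $g_i$. Hence \eqref{T} is a clock.

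For any clock, the transition maps are $C^1$ and commute with translation in the last coordinate. This defines $M_\nu$ and $\Psi$. The times of $\Psi$ and $\Phi$ are comparable on long orbit segments, by compactness. The quotient of $TM_\nu$ by the flow direction is the sum of the two invariant coordinate lines. They carry the continuous norms $\nu^u=e^G|d\bar x|$ and $\nu^s$. By \eqref{scale} and Lemma \ref{gibbs}, the first line is uniformly expanded and the second uniformly contracted.

Each line lifts to an invariant plane field containing the flow direction. On it, $D\Psi^t$ is triangular, with diagonal entries $1$ and the hyperbolic multiplier. The usual geometric series gives an invariant complement of the flow direction in each plane. Thus $\Psi$ is Anosov.
\end{proof}

By Whitney's smoothing theorem and \cite{Mu}, there is a $C^1$ diffeomorphism $M_\nu\to M$ arbitrarily $C^0$-close to the identity. If the atlas is $C^{1+\alpha}$, then $C^1$ approximation makes this diffeomorphism $C^{1+\alpha}$. To obtain a differentiable generator we use the following form of Hart's theorem \cite{Har}.

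\begin{lemma}\label{hart}
Embed $M$ in $\RR^N$, with tubular retraction $\Pi$. For a $C^1$ flow $\Psi$ and small $\e>0$, the map
\[\mathcal H_\e(p)=\Pi\Big(\int_0^1\Psi^{\e t}p\,dt\Big)\]
is a $C^1$ diffeomorphism, and $\mathcal H_\e\Psi^t\mathcal H_\e^{-1}$ is generated by a $C^1$ vector field. Both depend continuously on $\Psi$ in the $C^1$ topology.
\end{lemma}

\begin{proof}
As $\e\to0$, $\mathcal H_\e$ tends to the identity in $C^1$. The derivative of $\mathcal H_\e(\Psi^tp)$ at $t=0$ is
\[D\Pi\Big(\int_0^1\Psi^{\e t}p\,dt\Big)\,\frac{\Psi^\e p-p}{\e},\]
which is $C^1$ in $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Synchronize the flow. Proposition \ref{cone} and Theorem \ref{RN}, applied in both time directions, give a conformal pair. Proposition \ref{clock} gives a $C^1$ Anosov flow on $M_\nu$. Transfer it to $M$ and apply Lemma \ref{hart}. Then approximate its generator by a $C^\infty$ vector field and use structural stability. Each orbit-equivalence used is as close to the identity as we wish.
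\end{proof}

\subsection{The H\"older category}

In this subsection $\Phi$ is $C^{1+}$, and we use $C^{1+}$ product charts. Arc length on strong unstable leaves is a positive $J^u_\Phi$-conformal family. Indeed, the logarithmic derivative of stable holonomy has the properties that characterize $\beta_{J^u_\Phi}$ in Lemma \ref{beta}.

Let $\nu$ be a conformal pair with H\"older cocycles. Apply \eqref{eqgibbs} to $\nu^u$ and to arc length. Both cocycles grow at linear rates, so $x\mapsto\bar x$ is bi-H\"older, and likewise $y\mapsto\bar y$. By \eqref{trans}, the transverse structure is $C^{1+}$. The clock \eqref{T} then has $C^{1+}$ differences. Its functions are H\"older, with $\partial_zT_j$ locally bounded below. So $M_\nu$ is a $C^{1+}$ manifold and the identity $M\to M_\nu$ is bi-H\"older.

We obtain a marked flow. The pull-backs of its strong arc lengths differ from $\nu^u$ and $\nu^s$ by positive H\"older factors, because all of them are H\"older norms on the normal bundles of the weak foliations.

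\begin{lemma}\label{slide}
Let $h$ be an orbit-equivalence between $C^{1+}$ Anosov flows $\Psi,\Psi'$ that induces $C^{1+}$ diffeomorphisms of local cross-sections. Then $h$ can be slid along orbits to an orbit-equivalence that is a $C^{1+}$ diffeomorphism.
\end{lemma}

\begin{proof}
Locally there are continuous functions $\tau_j$ for which $p\mapsto\Psi'^{\,\tau_j(p)}hp$ is a $C^{1+}$ map. Their differences are $C^{1+}$. Averaging the $\tau_j$ with a smooth partition of unity gives a global $C^{1+}$ map $F_0$. It satisfies $F_0\Psi^tp=\Psi'^{\,c(p,t)}F_0p$ for a $C^{1+}$ cocycle $c$, and $c(\cdot,L)>0$ for large $L$. Put
\[F(p)=\Psi'^{\,\bar c(p)}F_0(p),\qquad \bar c(p)=\frac1L\int_0^Lc(p,t)\,dt .\]
The speed of $F$ along orbits is $c(p,L)/L>0$. So $F$ is a local diffeomorphism. It is bijective on lifted orbits and agrees with $h$ on the orbit space, so it is a diffeomorphism.
\end{proof}

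\begin{proof}[Proof of Theorem \ref{A}]
A marked flow determines a conformal pair with H\"older cocycles, by pulling back arc length. Theorem \ref{RN} shows that its Jacobian classes are admissible. Conversely, by the construction above, every conformal pair with H\"older cocycles arises in this way, up to positive H\"older factors. This proves surjectivity.

Equivalent marked flows give pairs that differ by positive continuous factors. Such a factor $e^u$ is automatically H\"older. Indeed, Lemma \ref{beta} gives $u(q)-u(p)=\beta_{a'}(p,q)-\beta_a(p,q)$ along stable plaques, and the reversed flow gives a similar formula along unstable plaques. Conversely, if two pairs differ by such factors, then $H'H^{-1}$ is transversely $C^{1+}$. By Lemma \ref{slide}, the marked flows are equivalent.

Now fix the cocycles. A factor that does not change the cocycle is constant along both weak foliations, by the same formulas, and hence is constant. By Theorem \ref{RN}, the fiber is therefore
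\[(\RR_{>0}^k/\RR_{>0})\times(\RR_{>0}^l/\RR_{>0})\cong\RR^{k-1}\times\RR^{l-1}.\]
Finally, by the Liv\v sic theorem, the periodic integrals of a H\"older function determine its pressure on each basic set. This gives the last assertion.
\end{proof}

\section{The Homotopy Type of the Space of Anosov Flows}\label{s5}

The inclusions $\cA^r(M)\subset\cA^1(M)$ are homotopy equivalences, and these spaces have the homotopy type of CW complexes \cite{Pal}. So we take $r=1$, and by structural stability we may assume that $\Phi$ is $C^\infty$. Let $\Gamma=\pi_1(M)$ act on $\widetilde M\cong\RR^3$.

The manifold $M$ is Haken, hyperbolic, or Seifert fibered over a hyperbolic orbifold. In each case, \emph{the group of diffeomorphisms homotopic to the identity includes into the space of maps homotopic to the identity by a weak homotopy equivalence}. See \cite{Wa,Hat1,Hat2,Iv}, \cite{GMT,Ga} and \cite{Sc,BO,MS}, respectively. The space of self-maps of $\widetilde M$ commuting with $\Gamma$ is contractible, and it covers the latter space of maps. Pulling back this covering gives:
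\begin{equation}\label{group}
\mathcal G=\{C^1\text{ diffeomorphisms of }\widetilde M\text{ commuting with }\Gamma\}\ \text{ is weakly contractible.}
\end{equation}

\subsection{The space of marked vector fields}

Let $\widehat\cA$ be the set of pairs $(X,[\widetilde H])$, where $X\in\cA^1(M)$ and $\widetilde H$ is an orbit-equivalence from the lift of $\Phi$ to the lift of $X$ that commutes with $\Gamma$. Two such maps are identified when they agree on the orbit space. Let $\mathcal Z(\Phi)$ be the group of these classes for $X=\Phi$.

Structural stability gives, near each $X_0$, orbit-equivalences $h_X$ from $X_0$ to $X$ that depend continuously on $X$, with $h_{X_0}={\rm Id}$. By expansiveness, any equivalence sufficiently close to $h_X$ agrees with it on lifted orbits. These local sections make $\widehat\cA$ a principal $\mathcal Z(\Phi)$-covering of
\[\mathcal O_0(\Phi)=\{X:\ X\text{ is orbit-equivalent to }\Phi\text{ by a map homotopic to the identity}\}.\]
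This set is open and closed in $\cA^1(M)$.

\begin{proposition}\label{contr}
The space $\widehat\cA$ is weakly contractible.
\end{proposition}

\begin{proof}
Let $(X_\kappa,[\widetilde H_\kappa])$, $\kappa\in\partial\mathbb D^n$, be a continuous family, with $n\ge1$. After a small homotopy, $X_\kappa$ is a continuous family of $C^\infty$ vector fields. Locally in $\kappa$ we can choose continuous representatives $\widetilde H_\kappa$. Different choices send a point into the same lifted orbit, which is an affine line, and they are increasing along orbits. Taking barycenters with a partition of unity gives a global continuous choice.

\medskip\noindent\emph{Step 1: transverse structures.}
Pull back the Jacobians and strong arc lengths of $X_\kappa$ by $H_\kappa$. This gives a continuous family of conformal pairs. It is equi-Walters, because the $X_\kappa$ have uniform hyperbolicity and H\"older constants and the $H_\kappa$ are equicontinuous. By Proposition \ref{cone}, it extends over $\mathbb D^n$. We take the extension constant along radii for $|\kappa|\ge1/2$. The coordinates $\bar x_\kappa,\bar y_\kappa$ and the derivatives \eqref{trans} are jointly continuous in the parameter and the point.

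\medskip\noindent\emph{Step 2: clocks.}
Call a family of clocks continuous if it is given by continuous functions on an open cover of the product of the parameter space with $M$, and the differences have jointly continuous derivatives in $(\bar x_\kappa,\bar y_\kappa)$. With fixed boxes, \eqref{T} is such a family over $\mathbb D^n$.

Over $\partial\mathbb D^n$ there is a second family: take the $X_\kappa$-time from a fixed smooth local section to $H_\kappa(p)$. To check its continuity, let $\omega_\kappa$ be the local $1$-form that vanishes on the weak stable bundle of $X_\kappa$ and has norm one on its strong unstable bundle. Then
\[d(\bar x_\kappa\circ H_\kappa^{-1})=\pm e^{-G_\kappa\circ H_\kappa^{-1}}\,\omega_\kappa\]
is jointly continuous, and the same holds for $\bar y_\kappa$.

Interpolate convexly between the two clocks on the collar $|\kappa|\ge1/2$, using the second on the boundary and the first near $|\kappa|=1/2$. Proposition \ref{clock} gives $C^1$ manifolds $M_\kappa$ with Anosov flows $\Psi_\kappa$. Their transition maps vary continuously in $C^1$. For $\kappa\in\partial\mathbb D^n$, the map $H_\kappa:M_\kappa\to M$ is a $C^1$ diffeomorphism conjugating $\Psi_\kappa$ to the flow of $X_\kappa$. In the charts it varies continuously in $C^1$.

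\medskip\noindent\emph{Step 3: returning to $M$.}
Consider the pairs $(\kappa,\widetilde F)$, where $\widetilde F:\widetilde M_\kappa\to\widetilde M$ is a $C^1$ diffeomorphism commuting with $\Gamma$. They form a principal $\mathcal G$-bundle over $\mathbb D^n$. Indeed, the fibers are nonempty by \cite{Mu}, and local sections are obtained as follows.

Given a diffeomorphism $F:M_{\kappa_0}\to M\subset\RR^N$, take finitely many charts $\phi_j^\kappa$ of $M_\kappa$, for $\kappa$ near $\kappa_0$. Take a partition of unity $\zeta^\kappa_j$ obtained by normalizing fixed smooth bump functions in these charts. Put
\[F_\kappa=\Pi\Big(\sum_j\zeta_j^\kappa\cdot F\circ(\phi_j^{\kappa_0})^{-1}\circ\phi_j^\kappa\Big).\]
This family is $C^1$-continuous in the charts and equals $F$ at $\kappa_0$. So it consists of diffeomorphisms for $\kappa$ near $\kappa_0$.

By \eqref{group}, the boundary section $\widetilde H_\kappa$ extends to a section $\widetilde F_\kappa$ over $\mathbb D^n$. The flows $F_\kappa\Psi^t_\kappa F_\kappa^{-1}$ form a continuous family of marked $C^1$ Anosov flows on $M$ that extends the given one. Apply Lemma \ref{hart} with one small $\e$ for all $\kappa$. This gives a map $\mathbb D^n\to\widehat\cA$. On the boundary the flows are $C^\infty$, so letting $\e$ decrease to $0$ is a homotopy in $\widehat\cA$ back to the given family.
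\end{proof}

\subsection{The group of self orbit-equivalences}

\begin{lemma}\label{Z}
The group $\mathcal Z(\Phi)$ is infinite cyclic if $\Phi$ is skew with transversely orientable weak foliations. It is trivial otherwise.
\end{lemma}

\begin{proof}
For transitive flows, and so for all $\RR$-covered flows \cite{Ba}, this is established in the proof of \cite[Theorem 1.1]{BG}. The generator is the one-step-up map, written $\widetilde\eta^{\,2}$ there. Barthelm\'e and Gogolev remark that transitivity is unnecessary. We include an argument for the non-$\RR$-covered case.

Let $\widetilde h$ represent an element of $\mathcal Z(\Phi)$. We use the following result of \cite[\S3]{BFFP}. Suppose that $\pi_1(M)$ is not virtually solvable, and that a homeomorphism commuting with $\Gamma$ preserves the lift of a taut foliation. Then its fixed leaves form a closed subset of the leaf space, and each component of the complement is an open interval. This applies to both weak foliations. As the leaf space is not a line, $\widetilde h$ fixes some stable leaf.

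On fixed stable leaves, $\widetilde h$ moves points a uniformly bounded leafwise distance. Otherwise, choose points $p_n$ in fixed leaves for which this distance tends to infinity. Using $\Gamma$, assume that $p_n\to p$. The leaf of $p$ is fixed, so it contains a path from $p$ to $\widetilde hp$. This path lifts to paths of bounded length in the leaves of the $p_n$. The lifts end in the plaques of $\widetilde hp_n$, because a lifted leaf meets a small chart in at most one plaque. This is a contradiction.

Distinct orbits in a lifted stable leaf diverge from each other, in that leaf, in the past. Hence $\widetilde h$ fixes every orbit in a fixed stable leaf. The same holds for unstable leaves. The union of the fixed orbits is thus nonempty and saturated by both foliations, so it is all of $\widetilde M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{contr}, $\mathcal O_0(\Phi)$ is path-connected. It is also open and closed, so it equals $\cA^1(\Phi)$. The same proposition shows that it is a $K(\mathcal Z(\Phi),1)$. Lemma \ref{Z} completes the proof.
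\end{proof}

\section{The Conjugacy Class of an Anosov Flow}\label{s6}

Let $\Phi$ be $C^{1+}$, and fix a conformal pair representing a point of $\cT(\Phi)$. We now write $(x,y)$ for the coordinates $(\bar x,\bar y)$, so that $\ell(R)$ is comparable to the longer side of $R$.

The strong unstable leaves are the level curves of a function $z+\xi^u(x,y)$ in the unstable plaques. The strong stable leaves are the level curves of $z+\xi^s(x,y)$ in the stable plaques. Both $\xi^u$ and $\xi^s$ are H\"older. With $F=\xi^u-\xi^s$ and $R=[x_1,x_2]\times[y_1,y_2]$, we have
\begin{equation}\label{box}
\Delta(R)=F(x_2,y_2)-F(x_1,y_2)-F(x_2,y_1)+F(x_1,y_1).
\end{equation}

\begin{lemma}\label{split}
Let $F$ be H\"older, and suppose that its mixed differences \eqref{box} are $O(\ell(R)^{1+\alpha})$, with $0<\alpha<1$. Then locally $F=P-Q$, where $P,Q$ are H\"older and $\partial_xP,\partial_yQ$ exist and are $C^\alpha$.
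\end{lemma}

\begin{proof}
We use a standard dyadic decomposition. Let $E^x_n$ and $E^y_n$ be convolution in $x$ and in $y$ with $2^n\varphi(2^n\cdot)$, where $\varphi$ is a smooth bump function of integral one. For a large $n_0$, put
\[P=E^x_{n_0}E^y_{n_0}F+\sum_{n\ge n_0}E^x_{n+1}(E^y_{n+1}-E^y_n)F,\qquad Q=-\sum_{n\ge n_0}(E^x_{n+1}-E^x_n)E^y_nF .\]
Since $F$ is H\"older, the series converge to H\"older functions. They telescope to $P-Q=F$.

Let $P_n$ be the $n$th term of the first series. Then $\partial_xP_n$ is the convolution of $F$ with a product kernel whose two factors both have mean zero. So we may replace $F$ in the convolution by a mixed difference over a rectangle of size $O(2^{-n})$. The same applies to the derivatives of $\partial_xP_n$. Therefore
\[|\partial_xP_n|\le C2^{-n\alpha},\qquad|\nabla\partial_xP_n|\le C2^{n(1-\alpha)}.\]
Summing, with the second bound for $2^{-n}$ above the distance between two points and the first bound for the other terms, gives $\partial_xP\in C^\alpha$. The proof for $Q$ is the same.
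\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Call a local function $T$ with $T\circ\Phi^t=T+t$ \emph{regular} if, in the coordinates $(x,y,T)$, the strong unstable and strong stable leaves are differentiable graphs over $x$ and $y$, with H\"older slopes $m^u(x,y)$ and $m^s(x,y)$. The partial derivatives of the difference of two regular functions are the differences of their slopes. So \emph{any two regular functions differ by a $C^{1+}$ function of $(x,y)$.}

Suppose that the marking is a conjugacy. The strong bundles of $\Psi$ are H\"older, so the time coordinates of its $C^{1+}$ product charts pull back to regular functions. Then
\[\Delta(R)=\oint_{\partial R}m^u\,dx+m^s\,dy .\]
Subtracting constants from $m^u$ and $m^s$ gives \eqref{temporal}. The italicized statement also shows that two such representatives are $C^{1+}$ conjugate.

Conversely, assume \eqref{temporal}, with $\alpha<1$. Apply Lemma \ref{split} and put
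\[T=z+\xi^u-P=z+\xi^s-Q .\]
This function is regular, with slopes $-\partial_xP$ and $-\partial_yQ$. These local functions form a $C^{1+}$ clock whose flow is $\Phi$ itself, with its original time. A $C^{1+}$ diffeomorphism $M_\nu\to M$ then gives the required conjugacy.

For the last assertion, let $\ell_0$ be the size of rectangles for the marked flow $(\Phi,{\rm Id})$. By the necessity just proved, $|\Delta|\le C\ell_0^{1+\alpha_0}$ for some $\alpha_0>0$. Fix $\theta<1$ with $\theta(1+\alpha_0)>1$. If $\|S_{f_u}+J^u_\Phi\|$ is small, then $J^u_\Phi(p,t)\ge-\theta S_{f_u}(p,t)-C$ for $t\ge0$. By \eqref{eqgibbs}, short $u$-arcs satisfy
\begin{equation}\label{holder}
{\rm length}(\gamma)\le C\,\nu^u(\gamma)^\theta .
\end{equation}
The stable side is the same. Hence $\ell_0\le C\ell^\theta$, and \eqref{temporal} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
(1) The flow is transitive, so $f_u,f_s$ determine a single point of $\cT(\Phi)$. The strong foliations are tangent to the contact structure. By Stokes' theorem, $|\Delta(R)|$ is comparable to the product of the Riemannian lengths of the two sides of $R$.

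The cocycle $J^u_\Phi+\theta_uS_{f_u}$ is nonnegative on periodic orbits. Every orbit segment is shadowed by a periodic orbit with a bounded amount of extra time. So this cocycle is bounded below for $t\ge0$, and \eqref{holder} holds with $\theta=\theta_u$. Together with the stable estimate, this gives $|\Delta|\le C\ell^{\theta_u+\theta_s}$. Thus $\theta_u+\theta_s>1$ is sufficient.

Conversely, let $p,q$ be periodic, and let $\theta_u(p),\theta_s(q)$ be the corresponding ratios. Choose $w\in\cF^s(p)\cap\cF^u(q)$. By \eqref{eqgibbs}, a strong unstable arc at $w$ of $\nu^u$-mass $\delta$ has length $\asymp\delta^{\theta_u(p)}$. A strong stable arc at $w$ of $\nu^s$-mass $\delta$ has length $\asymp\delta^{\theta_s(q)}$. The constants are independent of $\delta$. Applying \eqref{temporal} to the rectangles with these sides gives $\theta_u(p)+\theta_s(q)\ge1+\alpha$. Now take infima.

The Jacobians of $\Phi$ itself give $\theta_u+\theta_s=2$. For the other alternative, take a smooth $\chi\ge0$ equal to $1$ on one periodic orbit and to $0$ on another. The pressure $P_L$ of $-L\chi$ is nonnegative. So $f_u=f_s=-L\chi-P_L$ has zero pressure and gives $\theta_u,\theta_s=O(1/L)$.

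(2) Let $\Phi$ be the geodesic flow. Its product charts can be taken smooth, and $J^u_\Phi(p,t)=t=-J^s_\Phi(p,t)$. Choose a smooth $f$ close to $1$, not cohomologous to $1$, such that $-f$ has zero pressure. Take $f_u=f_s=-f$ and $\theta=1/\max f$. Then \eqref{holder} holds on both sides, so $|\Delta|\le C\ell^{2\theta}$.

Moving a pair $p,q$ on a strong stable leaf by $\delta$ changes $f(\Phi^tp)-f(\Phi^tq)$ by $O(\min\{\delta,e^{-t}\})$. Integrating in $t$ shows that the functions $G$ are $C^\alpha$ for every $\alpha<1$ in the smooth charts. By \eqref{holder}, they are $C^{\alpha\theta}$ in the new transverse coordinates. So the atlas constructed in the proof of Theorem \ref{D} has class $C^{1+\alpha'}$, where
\[\alpha'=\min\{\alpha\theta,\ 2\theta-1\}.\]
This exceeds $r-1$ when $\alpha$ and $\max f$ are close to $1$.

The product of $\nu^u$, $\nu^s$ and flow time is invariant, since the two multipliers cancel. Its density is independent of $T$ in the charts and is $C^{\alpha'}$. Finally, by the Liv\v sic theorem, the new flow has a periodic orbit whose unstable Jacobian differs from its period. So it is not $C^1$ conjugate to $\Phi$.
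\end{proof}

\end{document}
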